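\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{mtheorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Claim}[equation]{Claim}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[A continuum limit of multiphase curvature flow]{A continuum limit of multiphase curvature flow through topological changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit of planar multiphase curvature flow as the number of grains tends to infinity, when the surface tensions are the distances between points of a plane. The limit is a transport equation with global smooth solutions, and the convergence holds at a linear rate for arbitrarily disordered tessellations and through topological changes.
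\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The motion by curvature of a network of curves is the standard model for the grain boundaries of a two-dimensional polycrystal \cite{Mul,Bra}. Much is known when the number of grains is fixed. Classical solutions are treated in \cite{MNPS,INS}. Weak solutions were constructed by Kim and Tonegawa \cite{KT} for equal surface tensions, and by Laux and Otto \cite{LO} for unequal ones under an energy convergence hypothesis. Fischer, Hensel, Laux, and Simon \cite{FHLS} proved that a weak solution is stable with respect to a classical network, up to the first topological change of the latter and with constants that depend on it.

A polycrystal has a very large number of grains, however, and it is a basic open problem to derive a macroscopic equation from the motion of their boundaries. The kinetic equations used for this purpose \cite{HHNV,KMP} rest on closure assumptions, and the existence of a statistical limit is conjectural \cite{Sch}. One obstacle is that a large disordered network has very short edges, so that a macroscopic description has to survive many exchanges of neighbors.

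In this paper we solve this problem for the following class of models. Each grain carries a label $x\in\IR^2$, the surface tension between two grains is the distance between their labels, and every interface moves with normal velocity equal to its curvature. Thus the mobilities are the inverses of the tensions, as in the scheme of Esedo\u{g}lu and Otto \cite{EO}. The initial network may be any periodic Voronoi or Laguerre tessellation, deformed by any diffeomorphism. Nothing is assumed about the number of sides of the grains, their shapes, or the ratios of their areas. To the best of our knowledge, this is the first continuum limit of multiphase curvature flow that holds for disordered networks and past their topological changes.

The flows that we study do not coarsen: grains exchange neighbors, but keep their areas. The corresponding problem for coarsening networks with equal surface tensions remains open.

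\subsection{Main results}
We identify $\IR^2$ with $\IC$ and write $\la\cdot\,,\cdot\ra$ for the real inner product. Fix a lattice $\Lambda\subset\IC$, the torus $\IT=\IC/\Lambda$, and $P\in GL^+(2,\IR)$. Points of physical space are denoted by $y$ and labels by $x$. A map $X:\IC\to\IC$ is \emph{equivariant} if $X-P$ is $\Lambda$-periodic. Integrals with respect to $dy$ are taken over $\IT$.

A periodic network is described by the piecewise constant equivariant map $X$ that assigns to each point the label of its grain. Let $\tau$ be a unit tangent of an edge, let $\nu=i\tau$, and let $x_+$ and $x_-$ be the labels on the sides to which $\nu$ and $-\nu$ point. The \emph{tension} $\sigma>0$, the unit vector $n$, and the \emph{angle} $\theta$ of the edge are defined by
\begin{equation}\label{eq_angle}
x_+-x_-=\sigma n,\qquad \nu=e^{i\theta}n.
\end{equation}
Its curvature is $k=\partial_s\theta$, and it moves with velocity $k\nu$. At a junction, the outgoing tangents are required to satisfy the balance of forces $\sum\sigma_j\tau_j=0$.

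We call a network \emph{graded} if $\theta$ is a continuous periodic real-valued function on it. Since $\sum\sigma_jn_j=0$ around a junction, this implies the balance of forces. Conversely, at a triple junction whose labels form a positively oriented triangle, the balance of forces says that the three angles agree modulo $2\pi$. If these triangles tile the plane of labels, then the increment of $\theta$ around each grain vanishes by the Gauss-Bonnet formula. An exchange of neighbors which replaces one diagonal of a convex quadrilateral of labels by the other retains these properties.

Next we introduce the limit equation. A smooth equivariant diffeomorphism $Y$ has a polar decomposition
\[ DY=e^{-i\Theta}S,\qquad \partial Y=\tfrac12me^{-i\Theta},\qquad m:=\tr S, \]
where $S$ is symmetric and positive definite and $\partial=\frac12(\partial_1-i\partial_2)$. The function $\Theta$ can be taken to be real-valued and periodic, because a diffeomorphism of tori is isotopic to a linear one. We consider
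\begin{equation}\label{eq_limit}
\partial_tY+(u\cdot\nabla)Y=0,\qquad u=i\nabla\Theta,\qquad\Theta=-\arg\partial Y.
\end{equation}

To pass through topological changes we use a weak formulation. Let $M$ be the quotient of $\IC\times\IC$ by the translations $(x,y)\mapsto(x+P\lambda,y+\lambda)$, $\lambda\in\Lambda$. On $\EE=M\times S^1\times\IR$, with coordinates $(x,y,\nu,\theta)$, set
\[ \tau=-i\nu,\quad n=e^{-i\theta}\nu,\quad \partial_n=\la n,\nabla_x\ra,\quad\partial_\tau=\la\tau,\nabla_y\ra,\quad\partial_\nu=\la\nu,\nabla_y\ra. \]
A \emph{configuration} is a pair $(X,\mu)$, where $X$ is equivariant with $X-P\in L^\infty$ and $\mu$ is a finite measure on $\EE$ with compact support, such that
\begin{equation}\label{eq_conf}
\int(\Div_yf)(X(y),y)\,dy+\int\la\partial_nf,\nu\ra\,d\mu=0\qquad\text{for all }f\in C^1(M;\IC).
\end{equation}
A network, with a choice of $\theta$ on each edge, defines a configuration. Each edge contributes to $\mu$ the product of arc length on the segment $[x_-,x_+]$ with arc length on the edge, the two choices of $\nu$ being given equal weight. Then \eqref{eq_conf} is the divergence theorem, and $\mu(\EE)=|DX|(\IT)$ is the interfacial energy.

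A \emph{weak flow} on $[0,T]$ is a measurable family $(X_t,\mu_t)$, which is a configuration for $t=0$ and for almost every $t$, together with a function $k\in L^2(\mu_t\,dt)$. We require that $X_t$ be continuous in $L^1$, that $X_t-P$ and the masses and supports of $\mu_t$ be uniformly bounded, and that the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For almost every $t$, all $Z\in C^\infty(\IT;\IC)$, and all $\varphi\in C^\infty(M)$,
\[ \int k\la Z,\nu\ra\,d\mu_t=-\int\la\partial_\tau Z,\tau\ra\,d\mu_t,\qquad\int k\,\partial_n\varphi\,d\mu_t=-\int\theta\,\partial_\tau\partial_n\varphi\,d\mu_t. \]
\item For all $\varphi\in C^\infty(M\times[0,T])$, in the sense of distributions,
\[ \frac{d}{dt}\int\varphi(X_t(y),y,t)\,dy=\int\varphi_t(X_t(y),y,t)\,dy-\int k\,\partial_n\varphi\,d\mu_t. \]
\item For every smooth function $g(y,\theta,t)$ with $g+g_{\theta\theta}\geq0$, for $t_1=0$ as well as almost every $t_1$, and for almost every $t_2>t_1$,
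\[ \int g\,d\mu_{t}\bigg|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\big(g_t+k(\partial_\nu g-\partial_\tau g_\theta)-k^2(g+g_{\theta\theta})\big)\,d\mu_t\,dt. \]
\end{enumerate}
Here (a) says that $k$ is the curvature and the derivative of $\theta$, and (b) says that it is the normal velocity. When $g$ does not depend on $\theta$, (c) is Brakke's inequality. Every classical flow of graded networks is a weak flow, and it remains one when it is continued through finitely many topological changes; see Lemma~\ref{Lem_examples}.

Finally, let $\XX\subset\IC$ be a non-empty discrete set and $b:\XX\to\IR$ a function, both periodic under $P\Lambda$. The associated \emph{Laguerre tessellation} is the map $Q$ that sends $z\in\IC$ to the label $x\in\XX$ minimizing $|z-x|^2+b(x)$. For $b=0$ it is the Voronoi tessellation. Its \emph{mesh} is $\eps=\sup|Q(z)-z|$. If $Y_0$ is an equivariant diffeomorphism, then $Q\circ Y_0$ is a network. We regard it as a configuration by choosing the angles that satisfy $|\theta-\Theta_0|<\frac\pi2$; see \eqref{eq_alpha}. It need not satisfy the balance of forces.

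We can now state the main theorem.

\begin{mtheorem}[Continuum limit]\label{mainthm}
For every smooth equivariant diffeomorphism $Y_0$, equation \eqref{eq_limit} has a unique smooth solution $(Y_t)_{t\in[0,\infty)}$ by equivariant diffeomorphisms. Moreover, for each $T<\infty$ there is a constant $C=C(Y_0,T)$ such that the following holds for every Laguerre tessellation $Q$ of mesh $\eps\leq1$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There exists a weak flow starting from $Q\circ Y_0$ that is defined for all time.
\item Along every weak flow starting from $Q\circ Y_0$, the map $X_t$ takes values in $\XX$ almost everywhere, and each grain $\{X_t=x\}$ has constant area.
\item Every such flow on $[0,T]$ satisfies
\[ \sup_{t\leq T}\int|X_t-Y_t|\,dy\leq C\eps,\qquad\int_0^T\!\!\int|\theta-\Theta|^2\,d\mu_t\,dt\leq C\eps^2. \]
\item Its energy satisfies
\[ \int_0^T\Big|\mu_t(\EE)-2\int|\partial Y_t|\,dy\Big|\,dt\leq C\eps,\qquad\int_0^T\big|\mu_t(\EE)-|DX_t|(\IT)\big|\,dt\leq C\eps^2. \]
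\end{enumerate}
\end{mtheorem}

We do not prove that the flows in (i) are unique or piecewise smooth. As with other varifold solutions, $\mu_t$ might carry some mass in addition to the grain boundaries, and the last estimate in (iv) bounds this mass.

The proof rests on the observation that the solutions of \eqref{eq_limit} are themselves weak flows, in which the labels are spread out continuously. We obtain the flows in (i) as limits of such solutions, by letting the distribution of the labels concentrate on $\XX$. This requires global existence for \eqref{eq_limit} with an arbitrary Jacobian. When the Jacobian is constant, \eqref{eq_limit} is the Lagrangian mean curvature flow of the graph of $Y$, and global existence is due to Wang \cite{Wan}; see also Smoczyk \cite{Smo}. In general it is a generalized Lagrangian mean curvature flow in the sense of Behrndt \cite{Beh}, and we follow Wang's strategy of a gradient estimate and a blowup argument. The idea of treating the direction of the edges of a network as a Lagrangian angle appears, for equal tensions, in the work of Ilmanen, Neves, and Schulze \cite{INS}.

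The convergence is a consequence of the next result, in which no small parameter appears. Its constant does not depend on the number of grains, on their geometry, or even on the total energy.

\begin{mtheorem}[Weak-strong stability]\label{mainthm2}
Let $(Y_t)_{t\in[0,T]}$ be a smooth solution of \eqref{eq_limit} and let $\alpha\in(0,\frac\pi2)$. Then there is a constant $C=C(Y,\alpha)$ with the following property. For a weak flow $(X_t,\mu_t)$ on $[0,T']$, $T'\leq T$, set
\[ \mathcal D(t)=\int\min\big(|X_t-Y_t|^2,|X_t-Y_t|\big)\,dy. \]
Then
\[ \sup_{t\leq T'}\mathcal D(t)+\int_0^{T'}\!\!\int|\theta-\Theta|^2\,d\mu_t\,dt\leq C\,\mathcal D(0)+C\int\big(|\theta-\Theta_0|-\alpha\big)_+^2\,d\mu_0. \]
\end{mtheorem}

The comparison is in the spirit of \cite{FHLS}, and the vector fields $e^{i\Theta}x$, $x\in\XX$, play the role of the paired calibrations of Lawlor and Morgan \cite{LM}. Here, however, the strong solution is not a network. The tilt $\int|\theta-\Theta|^2d\mu_t$ arises as the dissipation of a distance between the label maps, and it need not be small initially.

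The resulting description is the following. On a macroscopic scale, the grains are carried along by the incompressible velocity field whose stream function is the common angle of the interfaces. The labels influence this motion only through the density $\det DY_0$, and the exchanges of neighbors do not influence it at all. As for the flows of Angenent, Haker, and Tannenbaum \cite{AHT}, the maps $Y_t$ are rearrangements of one another. The equilibria of \eqref{eq_limit} are the gradients of convex functions, up to a rotation.

\section{Proof of Theorem \ref{mainthm2}}
Throughout this section, $C$ denotes a constant that depends only on $Y$ and $\alpha$. We define the following functions of $(x,y,\theta,t)$:
\[ v=x-Y_t(y),\qquad w=\theta-\Theta(y,t),\qquad q=\min(|v|,1). \]
The matrix $G=e^{-i\Theta}S^{-1}e^{i\Theta}$ is symmetric and positive definite, and it satisfies
\begin{equation}\label{eq_G}
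G\,DY=e^{-i\Theta}.
\end{equation}
Set $\varphi=\sqrt{1+\la Gv,v\ra}-1$. This is a smooth function on $M\times[0,T]$, and it is comparable to $\min(|v|^2,|v|)$.

Fix $\alpha'\in(\alpha,\frac\pi2)$. Let $\beta\geq0$ be a smooth even function that vanishes exactly on $[-\alpha,\alpha]$, with $0\leq\beta''\leq2$ everywhere and $\beta''=2$ near infinity. Then
\begin{equation}\label{eq_beta}
\beta(w)\leq(|w|-\alpha)_+^2,\qquad(\beta')^2\leq4\beta,\qquad 1+w^2\leq C\beta(w)\ \text{ if }|w|\geq\alpha'.
\end{equation}
We will compare the three quantities
\[ E(t)=\int\varphi(X_t(y),y,t)\,dy,\qquad W(t)=\int w^2\,d\mu_t,\qquad B(t)=\int\beta(w)\,d\mu_t. \]

\begin{Lemma}\label{Lem_E}
$E$ is absolutely continuous, and for almost every $t$,
\[ E'\leq-\tfrac12W+C(E+B)+C\int q^2\,d\mu_t. \]
\end{Lemma}

\begin{proof}
By (a) and (b), $E$ is absolutely continuous and
\[ E'=\int\varphi_t\,dy+\int\theta\,\partial_\tau\partial_n\varphi\,d\mu_t. \]
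Here and below, integrands with respect to $dy$ are evaluated at $x=X_t(y)$. Apply \eqref{eq_conf} to $f=\Theta\,i\nabla_y\varphi$. Since $\Div_yf=-\la u,\nabla_y\varphi\ra$ and $\la\partial_nf,\nu\ra=\Theta\,\partial_\tau\partial_n\varphi$, we obtain
\begin{equation}\label{eq_Eprime}
E'=\int\big(\varphi_t+\la u,\nabla_y\varphi\ra\big)\,dy+\int w\,\partial_\tau\partial_n\varphi\,d\mu_t.
\end{equation}
By \eqref{eq_limit}, the operator $\partial_t+u\cdot\nabla_y$ annihilates $v$. So in the first integrand only $G$ is differentiated, and this integrand is at most $C\varphi$.

For the second integrand, we have $\partial_n\varphi=\la Gv,n\ra(1+\la Gv,v\ra)^{-1/2}$. The derivative of this expression in $y$ is bounded. Using $\partial_\tau v=-DY\tau$, \eqref{eq_G}, and $\tau=-ie^{i\theta}n$, we find that
\[ \partial_\tau\partial_n\varphi=-\la e^{-i\Theta}\tau,n\ra+O(q)=-\sin w+O(q). \]
Now $w\sin w\geq\frac2\pi w^2$ for $|w|\leq\frac\pi2$, so by \eqref{eq_beta} we have $w\sin w\geq\frac2\pi w^2-C\beta(w)$ for all $w$. As $\frac2\pi>\frac12$, the lemma follows from \eqref{eq_Eprime} and Young's inequality.
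\end{proof}

The last term in Lemma~\ref{Lem_E} is an integral over the interfaces, whereas $E$ is an integral over the grains. Since the grains may be arbitrarily thin, no trace inequality relates the two. We use instead that the label jumps across an interface in a direction determined by $\theta$.

\begin{Lemma}\label{Lem_trace}
For every $\eta>0$ there is a constant $C_\eta=C_\eta(Y,\alpha)$ such that for almost every $t$,
\[ \int q^2\,d\mu_t\leq\eta W+C_\eta(E+B). \]
\end{Lemma}

\begin{proof}
Let $a=\cos\alpha'\in(0,1)$, let $\delta\in(0,1]$, and write $r=|v|$. Define
\[ F(v)=h(r)\,v,\qquad h(r)=\frac{r^2}{\delta^2+r^2}\left(\frac{\delta^2+r^2}{1+r^2}\right)^{a/2},\qquad\chi=\frac{\delta^2}{\delta^2+r^2}. \]
Then
\begin{equation}\label{eq_h}
\tfrac12q^2\leq\frac{r^2}{1+r^2}\leq h\leq\min(1,\delta^{-2}r^2),\qquad h\chi^2\leq\delta^a\chi^{2-a/2}\leq\delta^a.
\end{equation}
The matrix $DF$ is symmetric with eigenvalues $h$ and $(1+\gamma)h$, where
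\[ \gamma=\frac{rh'}{h}=(2-a)\chi+\frac{a}{1+r^2},\qquad 0\leq\gamma\leq\min(2,\,a+2\chi). \]
In particular, $\la DF\,n,n\ra\geq h$ and $|\la DF\,n,in\ra|\leq\frac12\gamma h$.

We apply \eqref{eq_conf} to $f=e^{i\Theta}F(v)$. On the one hand,
\[ |\Div_yf|\leq C(1+r)h\leq C\delta^{-2}\varphi. \]
On the other hand, $\la\partial_nf,\nu\ra=\la DF\,n,e^{iw}n\ra$. If $|w|\leq\alpha'$, then by \eqref{eq_h},
\begin{align*}
\la\partial_nf,\nu\ra&\geq h\big(\cos w-\tfrac12\gamma|\sin w|\big)\geq h\big(\tfrac12a-\chi|w|\big)\\
&\geq\tfrac14ah-a^{-1}h\chi^2w^2\geq\tfrac18aq^2-a^{-1}\delta^aw^2.
\end{align*}
If $|w|>\alpha'$, then $\la\partial_nf,\nu\ra\geq-3\geq\frac18aq^2-C\beta(w)$ by \eqref{eq_beta}. Therefore
\[ \tfrac18a\int q^2\,d\mu_t\leq a^{-1}\delta^aW+CB+C\delta^{-2}E, \]
and it remains to choose $\delta$ so that $8a^{-2}\delta^a\leq\eta$.
\end{proof}

\begin{Lemma}\label{Lem_B}
There is a constant $C_1=C_1(Y,\alpha)\geq1$ such that $B(t)\leq B(0)+C_1\int_0^tW$ for almost every $t$.
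\end{Lemma}

\begin{proof}
The function $g=\beta(\theta-\Theta(y,t))$ is admissible in (c). The integrand on the right-hand side of (c) is then
\[ -\beta'\,\partial_t\Theta+\beta''\big(k\,\partial_\tau\Theta-k^2\big)-\big(\beta'k\,\partial_\nu\Theta+\beta k^2\big). \]
It vanishes for $|w|\leq\alpha$. For $|w|>\alpha$, we maximize each of the last two terms over $k$ and use \eqref{eq_beta}. This bounds the integrand by $C(1+|w|)\leq Cw^2$.
\end{proof}

We can now complete the proof of Theorem~\ref{mainthm2}. For small $\eta$, Lemmas~\ref{Lem_E} and \ref{Lem_trace} give $E'\leq-\frac14W+C(E+B)$. Set $\kappa=(8C_1)^{-1}$. Integrating and adding $\kappa$ times the inequality of Lemma~\ref{Lem_B}, we find that for almost every $t$,
\[ (E+\kappa B)(t)+\frac18\int_0^tW\leq(E+\kappa B)(0)+C\int_0^t(E+\kappa B). \]
The theorem follows from Gr\"onwall's inequality, the continuity of $E$, and \eqref{eq_beta}. \qed

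\section{Proof of Theorem \ref{mainthm}}
We first record some identities for a smooth solution $Y$ of \eqref{eq_limit}. Write
\[ S=\begin{pmatrix}p&r\\r&s\end{pmatrix},\qquad S^c=mI-S=-iSi,\qquad D_t=\partial_t+u\cdot\nabla, \]
and denote spatial derivatives of $p,r,s,m,\Theta$ by subscripts. The symmetry of the second derivatives of $Y$ reads
\begin{equation}\label{eq_curl}
r_1=p_2+r\Theta_2-s\Theta_1,\qquad r_2=s_1+p\Theta_2-r\Theta_1,
\end{equation}
or equivalently $\Div S^c=Su$. Differentiating \eqref{eq_limit} in space and using $u\cdot\nabla\Theta=0$ and $Du=i\nabla^2\Theta$, we get $D_tS-(\partial_t\Theta)\,iS=-S\,Du$. Taking the trace, before and after multiplication by $i$, yields
\begin{equation}\label{eq_evol}
D_tm=-\tr(S\,Du),\qquad m\,\partial_t\Theta=\tr(S^c\nabla^2\Theta).
\end{equation}
In particular, $\max|\Theta|$ is non-increasing. Let $\rho=\det D(Y_0^{-1})$, a positive $P\Lambda$-periodic function. As $\Div u=0$, we have at all times
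\begin{equation}\label{eq_det}
\det S=1/\rho(Y).
\end{equation}

We associate a measure with $Y$ as follows. Write $S=\sum_{j=1}^2\lambda_j\,\nu_j\otimes\nu_j$ in a measurable orthonormal eigenbasis, so that $S^c=\sum\lambda_j\,\tau_j\otimes\tau_j$. Let $\mu$ be the sum of the images of $\lambda_j\,dy$ under the maps $y\mapsto(Y(y),y,\nu_j,\Theta(y))$, again averaged over the sign of $\nu_j$. Since $DY=\sum\lambda_j\,n_j\otimes\nu_j$, the chain rule shows that $(Y,\mu)$ is a configuration.

\begin{Lemma}\label{Lem_examples}
The following are weak flows:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item any smooth solution of \eqref{eq_limit}, with $k=\la u,\nu\ra=\partial_\tau\Theta$;
\item any family of networks that is graded and moves smoothly by curvature except at finitely many times, provided that $X_t$ is continuous in $L^1$ and that $\mu_t$ is weakly continuous with uniformly bounded support.
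\end{enumerate}
In both cases equality holds in \textnormal{(c)}.
\end{Lemma}

\begin{proof}
Consider case (1). The first identity in (a) is $\Div S^c=Su$. The second is obtained by adding the identities \eqref{eq_conf} for $f=\varphi u$ and for $f=\Theta\,i\nabla_y\varphi$. Property (b) follows from $\partial_tY=-DY\,u=-\sum\lambda_jk_jn_j$. For (c), note that $\tr(S^cDu)=-\tr(S\,Du)$, so that \eqref{eq_evol} and $\Div S^c=Su$ give
\[ \partial_tm=-\Div(Su)-\la Su,u\ra,\qquad m\,\partial_t\Theta=\Div(S^c\nabla\Theta)-\la Su,\nabla\Theta\ra. \]
Integrating by parts, we find that the derivative of $\int g(y,\Theta,t)\,m\,dy$ equals
\[ \int\Big(mg_t+\la Su,\nabla_yg\ra-g\la Su,u\ra-\la S^c\nabla\Theta,\nabla_yg_\theta+g_{\theta\theta}\nabla\Theta\ra\Big)\,dy. \]
Written in the eigenbasis, this is the integrand in (c).

In case (2), consider first an interval on which the flow is smooth. The integral of $\partial_n\varphi$ over $[x_-,x_+]$ is $\varphi(x_+,y)-\varphi(x_-,y)$, so (b) is the transport formula for the grains. Both identities in (a) follow by integrating by parts along the edges. The boundary terms cancel at each junction: in the first identity because $\sum\sigma_j\tau_j=0$, and in the second because $\theta$ is continuous and the differences $\varphi(x_+,y)-\varphi(x_-,y)$ sum to zero.

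If a junction has velocity $V$, then $k_j=\la V,\nu_j\ra$, and therefore $\sum\sigma_jk_j=0$ and $\sum\sigma_j\la V,\tau_j\ra=0$. Along normal trajectories we have $\partial_t\theta=\partial_s^2\theta$ and $\partial_t\,ds=-k^2ds$. Hence
\[ \frac d{dt}\int g\,d\mu_t=\sum_{\text{edges}}\sigma\int\big(g_t+k\,\partial_\nu g+g_\theta\,\partial_s^2\theta-k^2g\big)\,ds. \]
Integrating the third term by parts produces no boundary terms and gives (c). The choice $g=1$ shows that $k\in L^2(\mu_t\,dt)$. By the continuity assumptions, the identities on consecutive intervals can then be added.
\end{proof}

\begin{Lemma}\label{Lem_global}
For every smooth equivariant diffeomorphism $Y_0$, equation \eqref{eq_limit} has a unique smooth solution on $[0,\infty)$.
\end{Lemma}

\begin{proof}
Uniqueness follows from Theorem~\ref{mainthm2} and Lemma~\ref{Lem_examples}.

For short-time existence we use the following result of Behrndt \cite{Beh}. Let a compact K\"ahler manifold carry a nowhere vanishing holomorphic volume form $\Omega$. Then any compact Lagrangian submanifold has a smooth short-time evolution with normal velocity $H-(\nabla\log|\Omega|)^\perp$, it remains Lagrangian, and this velocity equals $J\nabla\vartheta$, where $\vartheta$ is the phase of $\Omega$ along the submanifold.

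We apply this to $(\IC/P\Lambda)\times\IT$ with the metric $\rho(x)|dx|^2+|dy|^2$, the holomorphic coordinates $(\bar x,y)$, and $\Omega=d\bar x\wedge dy$. The graph $\{x=Y(y)\}$ is Lagrangian precisely when \eqref{eq_det} holds, and its phase is $\Theta+\frac\pi2$. For a tangent vector $\xi$ of the graph, the inner product of $(0,u)$ with $J\xi$ is $d\Theta(\xi)$. So $J\nabla\vartheta$ is the normal part of $(0,u)$, and the evolving graphs solve \eqref{eq_limit}. In non-parametric form, the same evolution reads
\begin{equation}\label{eq_system}
\partial_tY=a^{ij}(Y,DY)\,\partial_i\partial_jY+A(Y,DY),
\end{equation}
where $(a^{ij})$ is the inverse of $\big(\delta_{ij}+\rho(Y)\la\partial_iY,\partial_jY\ra\big)$, and $A$ is smooth and periodic in its first argument.

Suppose now that the maximal existence time $T$ is finite.

\begin{Claim}\label{Cl_gradient}
$m$ is bounded on $\IT\times[0,T)$.
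\end{Claim}

\begin{proof}
Here $c,C>0$ depend only on $\rho$. Consider a spatial maximum of $m$, and rotate the coordinates so that $r=0$ and $p\geq s$ at this point. By \eqref{eq_evol}, we have $\partial_tm=(p-s)\Theta_{12}$ there. Eliminating $r_{12}$ from the derivatives of \eqref{eq_curl} gives
\[ p_{22}-s_{11}=m\Theta_{12}+(p_1-r_2)\Theta_2+(s_2-r_1)\Theta_1. \]
With $d=\det S$, we also have
\begin{align*}
\Delta d&=s\Delta p+p\Delta s+2\la\nabla p,\nabla s\ra-2|\nabla r|^2,\\
sm_{11}+pm_{22}&=s\Delta p+p\Delta s+(p-s)(p_{22}-s_{11}).
\end{align*}
Since $sm_{11}+pm_{22}\leq0$ and $\nabla s=-\nabla p$, it follows that
\begin{equation}\label{eq_max}
-m\,\partial_tm\geq\Delta d+2|\nabla r|^2+(p-s)\big((p_1-r_2)\Theta_2+(s_2-r_1)\Theta_1\big).
\end{equation}

By \eqref{eq_det}, $c\leq ps\leq C$ and $|\nabla d|\leq Cm$. Assume that $m$ is so large that $p-s\geq m/2$. Then the identity $\nabla d=(s-p)\nabla p$ shows that $|\nabla p|=|\nabla s|\leq C$, so that by \eqref{eq_curl},
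\[ r_1=-s\Theta_1+O(1),\qquad r_2=p\Theta_2+O(1). \]
Furthermore, $\Delta Y=2\bar\partial(me^{-i\Theta})$ has length $m|\nabla\Theta|$ at our point. Hence \eqref{eq_det} gives $\Delta d\geq-Cm^2-Cm|\nabla\Theta|$. Substituting into \eqref{eq_max} and using $mp\geq ms\geq c$, we arrive at
\[ -m\,\partial_tm\geq m\big(s\Theta_1^2+p\Theta_2^2\big)-Cm|\nabla\Theta|-Cm^2\geq-Cm^2. \]
Thus $\max m$ grows at most exponentially.
\end{proof}

By Claim~\ref{Cl_gradient} and \eqref{eq_det}, the eigenvalues of $S$ are bounded above and below by positive constants. In particular, \eqref{eq_system} is uniformly parabolic. A bound on $D^2Y$ in a parabolic cylinder therefore gives a bound on $\partial_tY$, then a parabolic H\"older bound on $DY$, and then interior bounds on all derivatives by the Schauder estimates.

\begin{Claim}\label{Cl_hessian}
$D^2Y$ is bounded on $\IT\times[0,T)$.
\end{Claim}

\begin{proof}
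Otherwise there are points $(y_j,t_j)$ with $t_j\to T$ and
\[ K_j:=|D^2Y|(y_j,t_j)=\max_{\IT\times[0,t_j]}|D^2Y|\longrightarrow\infty. \]
By the preceding remark, a subsequence of the maps
\[ K_j\big(Y(y_j+K_j^{-1}y,\,t_j+K_j^{-2}t)-Y(y_j,t_j)\big) \]
converges locally smoothly on $\IC\times(-\infty,0]$ to a map $Y_\infty$ with $|D^2Y_\infty|(0,0)=1$. By \eqref{eq_det}, its Jacobian is a positive constant. Its angle $\Theta_\infty$ is a bounded ancient solution of the second equation in \eqref{eq_evol}, which is uniformly parabolic. The H\"older estimate of Krylov and Safonov \cite{KS}, applied on larger and larger cylinders, shows that $\Theta_\infty$ is constant.

Consequently, $e^{i\Theta_\infty}Y_\infty(\cdot,0)$ is the gradient of a convex function on $\IR^2$ whose Hessian has constant positive determinant. Such a function is a quadratic polynomial by J\"orgens' theorem \cite{Jor}. This contradicts $|D^2Y_\infty|(0,0)=1$.
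\end{proof}

So $Y_t$ converges smoothly as $t\to T$. The limit is equivariant and has positive Jacobian, hence is a diffeomorphism. The solution can therefore be continued past $T$, a contradiction.
\end{proof}

We turn to the network $X_0=Q\circ Y_0$. The edges of $Q$ are segments with unit normal $n$. So the normal $\nu$ of an edge of $X_0$ is a positive multiple of $(DY_0)^Tn=S_0e^{i\Theta_0}n$. Choose $\alpha=\alpha(Y_0)\in(0,\frac\pi2)$ such that the angle between $z$ and $S_0(y)z$ is at most $\alpha$ for all $y$ and all $z\neq0$. Then the angles of $X_0$ can be chosen so that
\begin{equation}\label{eq_alpha}
|\theta-\Theta_0|\leq\alpha\qquad\text{on the support of }\mu_0.
\end{equation}

\begin{Lemma}\label{Lem_existence}
There is a weak flow starting from $(X_0,\mu_0)$ that is defined for all time.
\end{Lemma}

\begin{proof}
The map $Q$ is the gradient of the convex function $\max_{x\in\XX}\big(\la x,z\ra-\frac12|x|^2-\frac12b(x)\big)$. Let $\chi_j$ be a standard mollifier of radius $1/j$ and set
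\[ Q_j(z)=(1-j^{-1})(Q*\chi_j)(z)+j^{-1}z,\qquad X_0^j=Q_j\circ Y_0. \]
Since $DQ_j$ is symmetric and positive definite, $X_0^j$ is an equivariant diffeomorphism. Writing $DQ_j=\sum_l\kappa_l\,z_l\otimes z_l$ with $\kappa_l>0$, we have
\[ \partial X_0^j=\tfrac12\sum_l\kappa_l\,z_l\,\overline{S_0e^{i\Theta_0}z_l}. \]
So the angle of $X_0^j$ can be chosen within $\alpha$ of $\Theta_0$.

Clearly $X_0^j\to X_0$ in $L^1$. The associated measures $\mu_0^j$ also converge weakly to $\mu_0$. Indeed, away from the vertices of $Q$, the map $Q*\chi_j$ is locally constant outside thin strips around the edges. In each strip it depends only on $\la z,n\ra$ and runs monotonically through $[x_-,x_+]$, so the strip contributes in the limit the measure of the corresponding edge of $X_0$. The contribution of the term $j^{-1}z$ tends to zero. The mass over the $\delta$-neighborhood of the vertices is $O(\delta)$ for large $j$.

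Let $(X_t^j,\mu_t^j,k^j)$ be the weak flows given by Lemmas~\ref{Lem_global} and \ref{Lem_examples}. Their angles are uniformly bounded, and (c) with $g=1$ gives
\begin{equation}\label{eq_energy}
\mu_t^j(\EE)+\int_0^t\!\!\int(k^j)^2\,d\mu^j\,dt=\mu_0^j(\EE)\leq C,
\end{equation}
with $C$ independent of $j$ and $t$. In particular, $\int|DX_t^j|\,dy\leq C$. By Fubini's theorem, there is a period parallelogram whose boundary is mapped by $X_t^j$ to a curve of bounded length. As $X_t^j$ is a homeomorphism, the image of the whole parallelogram has bounded diameter. So the oscillation of $X_t^j-P$ is uniformly bounded. Its mean is constant in time, because the velocity field in \eqref{eq_limit} is divergence-free with mean zero. Hence $X_t^j-P$ is uniformly bounded, and all the measures $\mu_t^j$ are supported in one compact set.

Since $\int|\partial_tX_t^j|\,dy\leq\int|k^j|\,d\mu_t^j$, the bound \eqref{eq_energy} shows that the curves $t\mapsto X_t^j$ are uniformly H\"older continuous in $L^1$. They are also bounded in $BV$. After passing to a subsequence, we may therefore assume that $X_t^j\to X_t$ in $L^1$, locally uniformly in $t$, and that
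\[ \mu_t^j\,dt\rightharpoonup\mu_t\,dt,\qquad k^j\mu_t^j\,dt\rightharpoonup k\,\mu_t\,dt. \]
By \cite[Theorem 2.34 and Example 2.36]{AFP}, the second limit does have this form, $k$ is square integrable, and
\[ \iint\psi k^2\,d\mu_t\,dt\leq\liminf_{j\to\infty}\iint\psi(k^j)^2\,d\mu_t^j\,dt \]
for every bounded continuous $\psi\geq0$.

We now integrate \eqref{eq_conf} and (a)--(c) against test functions of time, non-negative in the case of (c). Every term converges, except for the term $-k^2(g+g_{\theta\theta})$ in (c). This term is upper semicontinuous because $g+g_{\theta\theta}\geq0$. Using countable dense sets of test functions in \eqref{eq_conf} and (a), we conclude that $(X_t,\mu_t,k)$ is a weak flow.
\end{proof}

Lemmas~\ref{Lem_global} and \ref{Lem_existence} prove the existence statements of Theorem~\ref{mainthm}. Only the assertions about an arbitrary weak flow are left.

\begin{Lemma}
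Every weak flow starting from $(X_0,\mu_0)$ satisfies \textnormal{(ii)}, \textnormal{(iii)}, and \textnormal{(iv)}.
\end{Lemma}

\begin{proof}
Let $\varphi=\varphi(x)$ be smooth and $P\Lambda$-periodic. By (a) and (b), $\int\varphi(X_t)\,dy$ is constant. So the distribution of $X_t$ on $\IC/P\Lambda$ does not depend on $t$. By equivariance, this is (ii).

Next, $|X_0-Y_0|\leq\eps$, so that $\mathcal D(0)\leq C\eps^2$. The last term in Theorem~\ref{mainthm2} vanishes by \eqref{eq_alpha}. Since $\int|X_t-Y_t|\,dy\leq C\mathcal D(t)^{1/2}+\mathcal D(t)$, that theorem gives (iii).

For (iv), we use the notation of Section 2 and apply \eqref{eq_conf} to $f=e^{i\Theta}v$. As $\Div_yf=-m+O(|v|)$ and $\la\partial_nf,\nu\ra=\cos w$, we obtain
\[ \Big|\int\cos w\,d\mu_t-\int m\,dy\Big|\leq C\eps,\qquad 0\leq\mu_t(\EE)-\int\cos w\,d\mu_t\leq\tfrac12W. \]
Together with (iii), this proves the first estimate. Finally, \eqref{eq_conf} with $f=\la x-Py,e\ra Z(y)$, $e\in\IC$, shows that $DX_t$ is the projection to $\IT$ of the measure $(n\otimes\nu)\,\mu_t$. Since $X_t$ has discrete range, $DX_t$ is a jump measure and so has rank one. It follows that
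\[ \int\cos w\,d\mu_t=\int_\IT\tr\big(e^{i\Theta}DX_t\big)\leq|DX_t|(\IT)\leq\mu_t(\EE), \]
which gives the second estimate.
\end{proof}

\end{document}
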